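# The critical Ising model in four or more dimensions can be sampled in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a reweighted worm process for the zero-field ferromagnetic Ising model relaxes in a number of sweeps bounded by the bubble diagram, on every finite graph and at every temperature. On the critical $d$-dimensional torus this gives a bounded number of sweeps for $d\ge5$, and a polylogarithmic number for $d=4$. Combining the process with a recursive gluing of independent samples, we sample the Ising model on $n$ sites in time $n\log^{O(1)}n$, for every $d\ge4$ and all couplings up to and including the critical one. As a corollary, the critical susceptibility can be approximated in near-linear time.

## 1 Introduction

Given a finite graph $G=(V,E)$ with $n$ vertices and couplings $J\in[0,\infty)^E$, the zero-field ferromagnetic Ising model is the measure

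$$\mathbb P_J(\sigma)=\frac1{Z(J)}\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v\Big),\qquad \sigma\in\{-1,+1\}^V .$$

Its two-point function is $g(u,v)=g_J(u,v)=\mathbb E_J(\sigma_u\sigma_v)$. Inverse temperature $\beta$ corresponds to $J\equiv\beta$.

Monte Carlo studies of this model mostly take place on the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, at or near the critical point $\beta_c$ of $\mathbb Z^d$. This is also where they are most expensive. The relaxation time $t_{\rm rel}$ of a reversible chain is the reciprocal of its absolute spectral gap. A chain with local moves needs of order $n$ steps, or one *sweep*, to update every site, and at $\beta_c$ its relaxation time is typically $L^z$ sweeps with $z>0$. This is *critical slowing down*. Cluster [SW], multigrid [GoS] and worm [PS] algorithms were all designed to remove it, and it is natural to ask whether it can provably be removed.

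Away from $\beta_c$, the Glauber process is efficient. It mixes in $O(n\log n)$ steps for fixed $\beta<\beta_c$ [LS2], and in $n^{1+o(1)}$ steps from a suitable start for fixed $\beta>\beta_c$ [GhS]. At $\beta_c$, polynomial bounds are known for $d=2$ [LS1] and $d\ge5$ [BD]. However, its relaxation time in sweeps is at least of the order of the susceptibility, and on the critical torus with $d\ge5$ this is at least of order $L^{d/2}$ [LPS]. The Swendsen–Wang process also slows down in the mean-field setting, needing order $n^{1/4}$ sweeps on the critical complete graph [LNNP].

On general graphs, polynomial-time sampling goes back to [JS, RW], and the random-cluster process was shown to mix rapidly in [GuJ]. The fastest sampler we are aware of is that of Feng, Guo and Zhang [FGZ], which takes time $\widetilde O(n^2)$. Miao [Mi] recently obtained near-linear time at the tree uniqueness threshold, which for $\mathbb Z^d$ lies strictly below $\beta_c$.

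The worm process of Prokof'ev and Svistunov [PS] shows very little critical slowing down in simulations [DGS]. Collevecchio, Garoni, Hyndman and Tokarev [CGHT] proved that it is rapidly mixing, with $t_{\rm rel}\le4\Delta|E|n^4$ on connected graphs of maximum degree $\Delta$. Wolff [W] introduced a weight depending on the two ends of the worm, and used it to favour long worms.

In this article we choose the weight to favour short worms, and show that critical slowing down then disappears for $d\ge5$, and is at most polylogarithmic for $d=4$. A relaxation time bound alone does not give a fast sampler, since the empty configuration has exponentially small probability. We therefore also construct a warm start, by gluing two independent samples on overlapping halves of the system. The result is a multigrid algorithm that samples the critical model in near-linear time.

### 1.1 Outline

Section 1.2 fixes notation, and Section 1.3 states the results. Section 2 defines the weighted worm process. Its relaxation time is bounded in Section 3, and the bound is applied to the torus in Section 4. Section 5 constructs and analyses the sampler. Section 6 treats the susceptibility.

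### 1.2 Preliminaries

Graphs are simple, $\Delta$ is an upper bound on the degrees, and edges with $J_e=0$ are regarded as absent. We write $\mathcal M=\sum_v\sigma_v$ and $\sigma_e=\sigma_u\sigma_v$ for $e=uv$. Besides the FKG inequality, we use the following standard inequalities; see [D] for background.

* *Griffiths.* Spin correlations are nonnegative and increasing in $J$, also in the presence of a nonnegative field.
* *Lebowitz* [Le]. $\operatorname{cov}(\sigma_a\sigma_b,\sigma_u\sigma_v)\le g(a,u)g(b,v)+g(a,v)g(b,u)$.
* *Simon–Lieb* [Si, Li]. If $u\in K\subseteq V$ and $v\notin K$, then $g(u,v)\le\sum_{y\in K,\,z\notin K}g_K(u,y)J_{yz}\,g(z,v)$, where $g_K$ refers to the subgraph induced by $K$.
* *Newman* [N]. $\mathbb E_J(e^{h\mathcal M})\le\exp(h^2\mathbb E_J(\mathcal M^2)/2)$.

On $\mathbb Z^d$ and on tori, $|u-v|$ is the $\ell^\infty$ distance, and $0^{2-d}=\infty$. We take $L\ge3$. Constants $C$ depend only on $d$. The symbol $\kappa$ denotes a quantity which is at most $C$ if $d\ge5$, and at most $C\log^Cn$ if $d=4$. Both may change from line to line. Arithmetic operations, biased coins and uniform random choices have unit cost.

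### 1.3 Statement of Main Results

A *weight function* is a symmetric map $\psi:V\times V\to(0,1]$ with $\psi\ge g$. We set

$$S=\max_u\sum_v\psi(u,v),\qquad B=\max_u\sum_v\psi(u,v)^2,\qquad \psi_{\min}=\min_{u,v}\psi(u,v).$$

**Theorem 1.1.** *On any finite graph, for any couplings and any weight function, the worm process of Section 2.3 satisfies*

$$t_{\rm rel}\le 44\,\Delta\,SB/\psi_{\min}.$$

*In particular, if $\psi=\max(g,\bar\chi/n)$ with $\bar\chi=\max_u\sum_vg(u,v)$, then*

$$t_{\rm rel}\le176\,\Delta\,n\,\max_u\sum_vg(u,v)^2 .$$

On the torus an explicit weight suffices.

**Theorem 1.2.** *Let $d\ge4$ and $n=L^d$. There is $\kappa_0\ge1$, constant for $d\ge5$ and polylogarithmic in $n$ for $d=4$, with the following property. For all couplings $0\le J\le\beta_c$ on $\mathbb T_L$, the worm process with weight*

$$\psi(u,v)=\min\big\{1,\ \kappa_0\big(|u-v|^{2-d}+n^{-1/2}\big)\big\}$$

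*has $t_{\rm rel}\le Cn$ if $d\ge5$, and $t_{\rm rel}\le Cn\log^Cn$ if $d=4$. If $J\equiv\beta$, then also $t_{\rm rel}\ge\frac14n\tanh^4\beta$.*

Our main result is the following.

**Theorem 1.3.** *Let $d\ge4$ and $n=L^d$. There is a randomized algorithm which, given couplings $0\le J\le\beta_c$ on $\mathbb T_L$ and $\delta\in(0,1/2)$, outputs a configuration whose law is within total variation distance $\delta$ of $\mathbb P_J$, in time*

$$O\big(n\,\log^Cn\,\log^2(1/\delta)\big).$$

Since couplings may vanish, Theorem 1.3 includes boxes with free boundary conditions. Together with [GhS], it shows that for $d\ge4$ the Ising model on the torus can be sampled in time $n^{1+o(1)}$ at every fixed temperature.

**Remark 1.4.** We do not remove critical slowing down for $d=3$. There, Theorem 1.1 and the infrared bound give $t_{\rm rel}=O(L^4)$ on a critical box with free boundary conditions. Theorem 1.2 concerns the weighted process, and makes no claim about the original choice $\psi\equiv1$.

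## 2 Definition of the weighted PS measure and worm process

### 2.1 High temperature expansions

For $A\subseteq E$, let $\partial A$ be the set of vertices of odd degree in $(V,A)$, so that $\partial(A\triangle A')=\partial A\triangle\partial A'$. Put $x_e=\tanh J_e$ and $x^A=\prod_{e\in A}x_e$. For a family $\mathcal F$ of edge sets, let $\lambda(\mathcal F)=\sum_{A\in\mathcal F}x^A$. Define

$$\mathcal C_0=\{A:\partial A=\emptyset\},\qquad \mathcal C_{uv}=\{A:\partial A=\{u\}\triangle\{v\}\},$$

so that $\mathcal C_{uu}=\mathcal C_0$, and write $\lambda_0=\lambda(\mathcal C_0)$. The high temperature expansion (see [CGHT, §2.1]) gives

$$Z(J)=2^n\lambda_0\prod_e\cosh J_e,\qquad g(u,v)=\frac{\lambda(\mathcal C_{uv})}{\lambda_0}.\tag{2.1}$$

Let $\phi=\phi_J$ be the probability measure $\phi(A)=x^A/\lambda_0$ on $\mathcal C_0$.

A sample $A$ of $\phi_J$ yields a sample of $\mathbb P_J$ in linear time. Adding each edge to $A$ independently with probability $x_e$ gives the random-cluster measure [GrJ]. Assigning independent uniform signs to the resulting components gives $\mathbb P_J$ [ES].

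The next lemma is a form of the chain rule for backbones [AF]. Let $d_Y$ denote graph distance in $(V,Y)$, and let $g^k$ denote the $k$th power of the matrix $g$.

**Lemma 2.1.** *For all $v,w\in V$ and $k\ge0$,*

$$\sum_{Y\in\mathcal C_{vw}}x^Y\binom{d_Y(v,w)+k}{k}\le\lambda_0\,g^{k+1}(v,w).$$

*Proof.* Order the edges, and associate to $Y\in\mathcal C_{vw}$ a walk from $v$, as follows. At the current vertex, inspect the uninspected incident edges in order until one belongs to $Y$, and cross it. Stop on reaching $w$. By parity, the walk cannot get stuck earlier.

We claim that for every $H\subseteq E$, the total weight of the $Y\in\mathcal C_{vw}$ contained in $H$ whose walk visits $z_1,\dots,z_k$ in this order is at most

$$\lambda_H(\mathcal C_0)\,g(v,z_1)g(z_1,z_2)\cdots g(z_k,w).$$

Here $\lambda_H$ counts only subsets of $H$, and repetitions among the $z_i$ are allowed. For $k=0$ this follows from (2.1) and Griffiths' inequality.

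For $k\ge1$, let $\omega$ be the walk up to its first visit to $z_1$. Let $\bar\omega$ be the set of edges inspected so far, which is determined by $\omega$. Then $Y=\omega\cup Y'$ with $Y'\in\mathcal C_{z_1w}$ contained in $H\setminus\bar\omega$, and the rest of the walk is the walk of $Y'$. By induction, the weight is at most

$$\sum_\omega x^\omega\lambda_{H\setminus\bar\omega}(\mathcal C_0)\;g(z_1,z_2)\cdots g(z_k,w).$$

The union of $\omega$ with an even subgraph of $H\setminus\bar\omega$ is an element of $\mathcal C_{vz_1}$ whose walk is $\omega$. Hence the sum over $\omega$ is at most $\lambda_H(\mathcal C_{vz_1})\le\lambda_H(\mathcal C_0)g(v,z_1)$, which proves the claim.

The walk of $Y$ visits at least $d_Y(v,w)+1$ distinct vertices. It therefore visits at least $\binom{d_Y(v,w)+k}{k}$ different $k$-tuples in order. Summing the claim over $z_1,\dots,z_k$ gives the lemma. ∎

### 2.2 Weighted Prokof'ev–Svistunov measure

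Fix a weight function $\psi$, and note that $\psi(u,u)=1$. On $\mathcal W=\bigcup_{u,v}\mathcal C_{uv}$ define

$$\pi(A)=\frac{x^A}{Z_\psi}\times\begin{cases}n,&A\in\mathcal C_0,\\2\psi(u,v),&\partial A=\{u,v\},\end{cases}\qquad Z_\psi=\sum_{u,v}\psi(u,v)\lambda(\mathcal C_{uv}).$$

Conditioned on $\mathcal C_0$, the measure $\pi$ is $\phi$. Since $g\le\psi$, equation (2.1) gives

$$Z_\psi\le nB\lambda_0,\qquad\pi(\mathcal C_0)\ge1/B.\tag{2.2}$$

### 2.3 Worm process

From a state $A\in\mathcal W$, the process stays put with probability $1/2$. Otherwise it proceeds as follows.

* If $A\in\mathcal C_0$, choose $u$ uniformly from $V$ and put $w=u$. If not, let $(u,w)$ be a uniformly random ordering of $\partial A$.
* Choose each neighbour $w'$ of $w$ with probability $1/\Delta$. With the remaining probability, stay put.
* Move to $A'=A\triangle ww'$ with probability $\min\{1,\;x^{A'}\psi(u,w')/(x^A\psi(u,w))\}$.

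For $\psi\equiv1$ on a regular graph, this is the process studied in [CGHT].

Call a quadruple $(u,w,w',A)$ with $ww'\in E$ and $A\in\mathcal C_{uw}$ a *step* from $A$ to $A'=A\triangle ww'$. Its *capacity* is

$$c=\min\{x^A\psi(u,w),\ x^{A'}\psi(u,w')\}.$$

If $P$ is the transition matrix and $A\ne A'$, then $\pi(A)P(A,A')$ is the total capacity of the steps from $A$ to $A'$, divided by $2\Delta Z_\psi$. Hence $P$ is reversible with respect to $\pi$, and its Dirichlet form is

$$\mathcal E(f)=\frac{Q(f)}{4\Delta Z_\psi},\qquad Q(f)=\sum_{\rm steps}c\,\big(f(A)-f(A')\big)^2.\tag{2.3}$$

Since $P$ is lazy, $t_{\rm rel}$ is the least constant for which $\operatorname{var}_\pi f\le t_{\rm rel}\,\mathcal E(f)$ holds for all $f$.

## 3 Proof of the Relaxation Time Bound

We treat even subgraphs and open worms separately.

**Lemma 3.1.** *For every $f:\mathcal W\to\mathbb R$, we have $\operatorname{var}_\phi f\le Q(f)/(2\lambda_0)$.*

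**Lemma 3.2.** *There is a coupling of $X\sim\pi$ and $X^*\sim\phi$ such that, for every $f:\mathcal W\to\mathbb R$,*

$$\mathbb E\big(f(X)-f(X^*)\big)^2\le\frac{5SB}{\psi_{\min}}\,\frac{Q(f)}{Z_\psi}.$$

We first deduce the theorem from these lemmas.

*Proof of Theorem 1.1.* By the two lemmas, (2.2) and $n\le S/\psi_{\min}$,

$$\operatorname{var}_\pi f\le\mathbb E\big(f(X)-\mathbb E_\phi f\big)^2\le2\,\mathbb E\big(f(X)-f(X^*)\big)^2+2\operatorname{var}_\phi f\le\frac{11SB}{\psi_{\min}}\frac{Q(f)}{Z_\psi}.$$

The first bound now follows from (2.3).

For the second, let $b=\max_u\sum_vg(u,v)^2$. By Cauchy–Schwarz, $\bar\chi^2\le nb$. Hence $\psi=\max(g,\bar\chi/n)$ has $S\le2\bar\chi$, $B\le2b$ and $\psi_{\min}\ge\bar\chi/n$. ∎

Flipping the cycles in the symmetric difference of two configurations is the basis of the arguments in [JS, CGHT, FGZ]. We combine it with Enflo's inequality [E]: if $F:\{0,1\}^k\to\mathbb R$ and $z$ is uniform, then

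$$\mathbb E\big(F(z)-F(\bar z)\big)^2\le\sum_{i=1}^k\mathbb E\big(F(z)-F(z^i)\big)^2,\tag{3.1}$$

where $\bar z$ has every coordinate flipped and $z^i$ only the $i$th. In terms of Fourier coefficients, the two sides are $4\sum_{|I|\text{ odd}}\hat F(I)^2$ and $4\sum_I|I|\hat F(I)^2$.

*Proof of Lemma 3.1.* For each $D\in\mathcal C_0$, fix a decomposition of $D$ into edge-disjoint cycles, and orient each cycle. Let $X,Y\sim\phi$ be independent, and let $\gamma_1,\dots,\gamma_k$ be the cycles of $D=X\triangle Y$.

The maps $(X,Y)\mapsto(X\triangle\gamma_i,Y\triangle\gamma_i)$ preserve $D$ and the weight $x^Xx^Y$. They commute, and applying all of them exchanges $X$ and $Y$. Applying (3.1) on each orbit gives

$$2\operatorname{var}_\phi f=\mathbb E\big(f(X)-f(Y)\big)^2\le\mathbb E\sum_i\big(f(X)-f(X\triangle\gamma_i)\big)^2.$$

Let $\gamma$ be one of the cycles and $u$ a vertex on it. List its edges $e_1,e_2,\dots$ starting from $u$, and put $A^u_j=X\triangle\{e_1,\dots,e_j\}$. Each move from $A^u_j$ to $A^u_{j+1}$ is a step with first entry $u$. Cauchy–Schwarz costs a factor $|\gamma|$, which is cancelled by averaging over the $|\gamma|$ choices of $u$:

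$$\big(f(X)-f(X\triangle\gamma)\big)^2\le\sum_{u\in\gamma}\sum_j\big(f(A^u_j)-f(A^u_{j+1})\big)^2.$$

A given step $(u,w,w',A)$ occurs at most once in these sums. It remains to show that it occurs with probability at most $c/\lambda_0$.

If it occurs with $A=A^u_j$, put $Y_j=Y\triangle\{e_1,\dots,e_j\}\in\mathcal C_{uw}$. Given the step, $Y_j$ determines $(X,Y)$. Indeed, $D=A\triangle Y_j$, the cycle $\gamma$ is the one containing $ww'$, and $u$ then determines $e_1,\dots,e_j$. Moreover $x^Xx^Y=x^Ax^{Y_j}$. The probability is therefore at most

$$x^A\lambda(\mathcal C_{uw})/\lambda_0^2\le x^A\psi(u,w)/\lambda_0.$$

Using $Y_{j+1}$ instead gives the bound $x^{A'}\psi(u,w')/\lambda_0$. The smaller of the two bounds is $c/\lambda_0$. ∎

*Proof of Lemma 3.2.* For edge sets with $X\cup Y\subseteq T$, define

$$\mu(X,Y,T)=\prod_{e\in X\triangle Y}x_e\prod_{e\in T\setminus(X\triangle Y)}x_e^2\prod_{e\notin T}(1-x_e^2).$$

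The set $T$ plays the role of the trace of a double random current [A, LW]. Summing over $T$ gives $x^Xx^Y$. Also, $\mu$ is unchanged when $X$ and $Y$ are both replaced by their symmetric difference with a subset of $T$.

Choose $u,v\in V$, $X\in\mathcal C_{uv}$, $Y\in\mathcal C_0$ and $T$ with probability $\psi(u,v)\mu(X,Y,T)/(Z_\psi\lambda_0)$. Then $X\sim\pi$. Let $\gamma$ be a shortest path in $T$ from $v$ to $u$, selected by a fixed rule depending only on $(u,v,T)$. Denote its vertices by $v=w_0,w_1,\dots$ and its edges by $e_1,e_2,\dots$, and put $X^*=X\triangle\gamma$.

Switching along $\gamma$ is a $\mu$-preserving bijection from triples with $(X,Y)\in\mathcal C_{uv}\times\mathcal C_0$ to triples with $(X,Y)\in\mathcal C_0\times\mathcal C_{uv}$. Hence $X^*\sim\phi$.

Put $A_j=X\triangle\{e_1,\dots,e_j\}\in\mathcal C_{uw_j}$ and $Y_j=Y\triangle\{e_1,\dots,e_j\}\in\mathcal C_{vw_j}$. The numbers $\alpha_j=(S+j)(S+j+1)/S$ are increasing and satisfy $\sum_{j\ge0}1/\alpha_j=1$. By Cauchy–Schwarz,

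$$\big(f(X)-f(X^*)\big)^2\le\sum_j\alpha_j\big(f(A_j)-f(A_{j+1})\big)^2.\tag{3.2}$$

We bound the expected coefficient in (3.2) of a fixed step $(u,w,w',A)$. Given the step and $v$, the pair $(Y_j,T)$ determines $(X,Y,T)$. Since $\gamma$ is a shortest path and $Y_j\subseteq T$,

$$j=d_T(v,w)\le d_{Y_j}(v,w).$$

The expected coefficient is therefore at most

$$\frac{x^A}{Z_\psi\lambda_0}\sum_v\psi(u,v)\sum_{Y'\in\mathcal C_{vw}}x^{Y'}\alpha_{d_{Y'}(v,w)}.$$

Now $\alpha_j\le S+2\binom{j+1}1+\frac2S\binom{j+2}2$. By Lemma 2.1 and $g\le\psi$, the last display is at most

$$\frac{x^A}{Z_\psi}\Big(S\psi^2+2\psi^3+\frac2S\psi^4\Big)(u,w),$$

where the powers are matrix powers. The entries of $\psi^2$ are at most $B$ by Cauchy–Schwarz, so those of $\psi^{k+2}$ are at most $S^kB$. This gives the bound $5SB\,x^A/Z_\psi$.

Using $Y_{j+1}$ and $\alpha_j\le\alpha_{j+1}$ gives the same bound with $A'$ in place of $A$. Since $c\ge\psi_{\min}\min(x^A,x^{A'})$, the lemma follows. ∎

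## 4 The worm process on the torus

From now on $d\ge4$ and $n=L^d$.

### 4.1 Known bounds on $\mathbb Z^d$

Let $g_\beta(y)$ and $\chi(\beta)=\sum_yg_\beta(y)$ be the two-point function and susceptibility on $\mathbb Z^d$. Let $m(h)$ be the magnetization at $\beta_c$ in a field $h>0$. Let $g^L_\beta$ be the two-point function on $\mathbb T_L$ with $J\equiv\beta$. Put $\mathcal L(t)=1$ for $d\ge5$, and $\mathcal L(t)=(1+|\log t|)^C$ for $d=4$. We use the following results, in which $0<t<\beta_c$ and $0<h<1$.

**(Z1)** $g_{\beta_c}(y)\le C|y|^{2-d}$. This is the infrared bound [FSS, MM].

**(Z2)** $\chi(\beta_c-t)\le C\mathcal L(t)/t$ [A, AG].

**(Z3)** $m(h)\le C\mathcal L(h)h^{1/3}$ [AF].

**(Z4)** For $\beta=\beta_c-t$, there is a set $K\ni0$ of diameter at most $C\mathcal L(t)t^{-1/2}$ such that

$$\beta\sum_{y\in K,\ z\notin K,\ y\sim z}g_{K,\beta}(0,y)<\tfrac12 .$$

This is due to Duminil-Copin and Panis [DP]. If $2r$ is the least admissible diameter bound, they prove that $g_\beta(y)\ge C^{-1}|y|^{2-d}$ for $2\le|y|\le r$, with an extra factor $1/\log|y|$ when $d=4$. Summing over $y$ and using (Z2) gives the form stated here.

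**(Z5)** For $\beta<\beta_c$ and $|y|\le L/2$,

$$g^L_\beta(y)\le\sum_{k\in\mathbb Z^d}g_\beta(y+Lk),\qquad\sum_{k\ne0}g_\beta(y+Lk)\le C\chi(\beta)/L^d.$$

The first inequality is proved in [LPS]. The second is trivial for $L<4d$. Otherwise, recall from [MM] that $g_\beta(y')\le g_\beta(z)$ whenever $|y'|\ge d|z|$. For $k\neq0$, this bounds $g_\beta(y+Lk)$ by the average of $g_\beta$ over the lattice points of $\frac L{4d}(k+[-\frac12,\frac12)^d)$. These cubes are disjoint, and each contains at least $L^d/C$ lattice points.

### 4.2 Bounds on the torus

We need to compare a torus with larger tori that cover it. The first inequality below is a case of a theorem of Ruozzi [Ru].

**Lemma 4.1.** *Let $M=2^jL$, and lift couplings $J$ on $\mathbb T_L$ periodically to $\mathbb T_M$. Let $\tilde a$ be a lift of a vertex $a$. Then*

$$Z_M(J)\le Z_L(J)^{(M/L)^d},\qquad g^L_J(a,b)\le\sum_{\tilde b}g^M_J(\tilde a,\tilde b),$$

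*where $\tilde b$ ranges over the lifts of $b$. In a uniform field $h\ge0$, the magnetization at $a$ is at most that at $\tilde a$.*

*Proof.* Doubling one period at a time, it suffices to treat a double cover of a graph $(V,E)$. Let $\sigma_v,\sigma_v'$ be the spins above $v$. Put $\xi_v=(\sigma_v+\sigma'_v)/2$ and $\zeta_v=(\sigma_v-\sigma'_v)/2$, so that one of these is $\pm1$ and the other is $0$. The exponent of the Gibbs weight is

$$2\sum_{uv}J_{uv}(\xi_u\xi_v+s_{uv}\zeta_u\zeta_v)+2h\sum_v\xi_v,$$

with $s_{uv}=-1$ if the lifts of $uv$ change sheet, and $s_{uv}=1$ otherwise. The trivial cover, consisting of two disjoint copies, has $s\equiv1$.

Given $U=\{v:\xi_v\ne0\}$, the field $\xi$ is a ferromagnetic Ising model on $U$ which does not depend on $s$. The weight of $U$ is

$$Z_U(2J,2h)\,Z_{V\setminus U}(2J,0)\,R(U).$$

Here $R(U)\le1$ is the probability, in the random-cluster measure on $V\setminus U$, that no open cycle has $\prod s_e=-1$. That event is decreasing, and the random-cluster measure increases with its domain, so $R$ is increasing in $U$. For the trivial cover $R\equiv1$. This proves the first inequality.

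By Griffiths' inequality, $Z_{U\cup\{v\}}/Z_U$ is increasing in $U\not\ni v$, so for the trivial cover the law of $U$ satisfies the FKG lattice condition. The conditional expectations of $\xi_a$ and $\xi_a\xi_b$ are increasing in $U$. By FKG, reweighting by $R$ can only increase $\mathbb E\xi_a$ and $\mathbb E(\xi_a\xi_b)$.

In any double cover, $\mathbb E\xi_a$ is the magnetization at $\tilde a$, and $2\,\mathbb E(\xi_a\xi_b)=\sum_{\tilde b}\mathbb E(\sigma_{\tilde a}\sigma_{\tilde b})$. For the trivial cover these equal the magnetization at $a$ and, when $h=0$, the correlation $g(a,b)$. ∎

The following bound is proved in [LPS] for $d\ge5$ at distance of order $n^{-1/2}$ below $\beta_c$. We need it at $\beta_c$, and for $d=4$.

**Lemma 4.2.** *There is $\kappa_0\geq1$, of the same form as $\kappa$, such that $g^L_{\beta_c}(y)\le\kappa_0(|y|^{2-d}+n^{-1/2})$ for all $y\in\mathbb T_L$.*

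*Proof.* Let $\chi_L=\sum_yg^L_{\beta_c}(y)$ and $h=(n\chi_L)^{-1/2}$. By Newman's inequality, the magnetization on $\mathbb T_L$ at $(\beta_c,h)$ is

$$\frac{\mathbb E(\mathcal M\sinh h\mathcal M)}{n\,\mathbb E(\cosh h\mathcal M)}\ge e^{-1/2}h\chi_L .$$

By Lemma 4.1 with $j\to\infty$, and uniqueness of the Gibbs state in a positive field, it is also at most $m(h)$. So (Z3) gives $\chi_L^3\le\kappa h^{-2}=\kappa n\chi_L$. Thus $\chi_L\le\kappa_1\sqrt n$ for some $\kappa_1\ge1$ of the same form as $\kappa$.

Let $t=\beta_c/(2\kappa_1\sqrt n)$. By (Z1), (Z2) and (Z5),

$$g^L_{\beta_c-t}(y)\le C|y|^{2-d}+\kappa n^{-1/2},\qquad\text{and hence}\qquad\|g^L_{\beta_c-t}\|_2\le\kappa.$$

Lebowitz' inequality gives $\partial_\beta g^L_\beta(y)\le\sum_{a\sim b}g^L_\beta(a)g^L_\beta(y-b)$, summed over ordered pairs of neighbours. For $\beta\le\beta_c$, Young's inequality then yields $\partial_\beta\|g^L_\beta\|_2\le2d\chi_L\|g^L_\beta\|_2$. Since $t\chi_L\le C$, we have $\|g^L_\beta\|_2\le\kappa$ throughout $[\beta_c-t,\beta_c]$.

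By Cauchy–Schwarz, $\partial_\beta g^L_\beta(y)\le2d\|g^L_\beta\|_2^2\le\kappa$ on this interval. Integrating over it adds at most $\kappa n^{-1/2}$. ∎

For $\Lambda\subseteq\mathbb T_L$ and $u,v\in\Lambda$, define

$$\psi_\Lambda(u,v)=\min\big\{1,\ \kappa_0\big(|u-v|^{2-d}+|\Lambda|^{-1/2}\big)\big\}.$$

**Lemma 4.3.** *For any couplings $0\le J\le\beta_c$ on the subgraph induced by $\Lambda$, the map $\psi_\Lambda$ is a weight function with $B\le\kappa$. The corresponding worm process has $t_{\rm rel}\le\kappa|\Lambda|$.*

*Proof.* Lemma 4.2 and Griffiths' inequality give $\psi_\Lambda\ge g$. Summing $\psi_\Lambda^2$ gives $B\le\kappa$. Also

$$\sum_{v\in\Lambda\setminus\{u\}}|u-v|^{2-d}\le C|\Lambda|^{2/d}\le C|\Lambda|^{1/2}.$$

Therefore $S\le\min\{|\Lambda|,C\kappa_0|\Lambda|^{1/2}\}$, while $\psi_{\min}\ge\min\{1,\kappa_0|\Lambda|^{-1/2}\}$. Hence $S/\psi_{\min}\le C|\Lambda|$, and Theorem 1.1 applies. ∎

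*Proof of Theorem 1.2.* The upper bounds are Lemma 4.3 with $\Lambda=\mathbb T_L$.

For the lower bound, fix an edge $e$, let $f(A)=\mathbf 1(e\in A)$, and put $x=\tanh\beta$. By translation invariance, a stationary transition flips $e$ with probability at most $1/n$, so $\mathcal E(f)\le1/n$. Flipping a fixed plaquette containing $e$ is a bijection which changes $f$, and changes $\pi(A)$ by a factor at most $x^{-4}$. Hence $\operatorname{var}_\pi f\ge x^4/4$. ∎

## 5 Proof of Near-Linear Time Sampling

### 5.1 Gluing independent samples

For two coupling vectors on the same graph, let $\vee$ and $\wedge$ denote the edgewise maximum and minimum, and define

$$W(J,J')=\frac{Z(J\vee J')\,Z(J\wedge J')}{Z(J)\,Z(J')}.$$

The next lemma is an algorithmic form of the switching lemma for unequal couplings [GHS, ADS].

**Lemma 5.1.** *From independent samples $X\sim\phi_J$ and $X'\sim\phi_{J'}$, one can compute in linear time a random even subgraph whose law is at most $W(J,J')\,\phi_{J\vee J'}$, pointwise.*

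*Proof.* Write $x=\tanh J$, $x'=\tanh J'$, $\bar x=x\vee x'$ and $\underline x=x\wedge x'$. Let $D=X\triangle X'$. Form a set $T$ by including each edge $e$ independently, with probability

$$\begin{cases}\underline x_e/x_e,&e\in X\setminus X',\\ \underline x_e/x'_e,&e\in X'\setminus X,\\1,&e\in X\cap X',\\ \bar x_e\underline x_e,&e\notin X\cup X'.\end{cases}$$

Let $Y$ be a uniformly random even subgraph of $(V,T)$, and output $D\triangle Y$. To sample $Y$ in linear time, toss fair coins for the edges of $T$ outside a spanning forest of $T$, and then fix the parities from the leaves inwards.

Inspecting each edge shows that the probability of a triple $(X,X',T)$ is either $0$ or $q(D,T)/(\lambda_0(J)\lambda_0(J'))$, where

$$q(D,T)=\prod_{e\in D\cap T}\underline x_e\prod_{e\in D\setminus T}(\bar x_e-\underline x_e)\prod_{e\in T\setminus D}\bar x_e\underline x_e\prod_{e\notin D\cup T}(1-\bar x_e\underline x_e).$$

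When it is nonzero, $X\setminus T=\{e\in D\setminus T:x_e>x'_e\}$. So for given $(D,T)$, any two possible values of $X$ differ by an even subgraph of $T$, and their number is at most the number of choices for $Y$. Consequently, for $A,Y_0\in\mathcal C_0$,

$$\mathbb P(D\triangle Y=A,\ Y=Y_0)\le\sum_{T\supseteq Y_0}\frac{q(A\triangle Y_0,T)}{\lambda_0(J)\lambda_0(J')}=\frac{\bar x^{A}\,\underline x^{Y_0}}{\lambda_0(J)\lambda_0(J')}.$$

The equality holds because the sum factorizes over edges. Now sum over $Y_0$ and use (2.1), in which the factors $\cosh J_e$ cancel. ∎

The worm process then corrects the bias, at a cost logarithmic in $W$.

**Lemma 5.2.** *Let $0\le J\le\beta_c$ be couplings on $\Lambda\subseteq\mathbb T_L$. Let $W\ge1$ and $\eta\in(0,1/2)$ be given. From a random even subgraph with law at most $W\phi_J$, one can compute one with law within total variation distance $3\eta$ of $\phi_J$, in time $\kappa|\Lambda|\log(1/\eta)\log(W/\eta)$.*

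*Proof.* Run the worm process with weight $\psi_\Lambda$ from the given subgraph. Each transition takes constant time. Inspect the state at times $\tau,2\tau,\dots,N\tau$, and output the first inspected state which lies in $\mathcal C_0$. If there is none, output the empty graph. Using the bounds of Lemma 4.3, choose

$$N\ge B\log(1/\eta),\qquad\tau\ge t_{\rm rel}\log(NWB/\eta).$$

Let $\nu_k$ be the law of the state at time $k\tau$, restricted to the event that the first $k$ inspections fail, and let $|\nu_k|$ be its mass. By (2.2), $\nu_0\le WB\pi$. By stationarity, $\nu_k\le WB\pi$ for all $k$. Hence

$$\big\|\nu_kP^\tau-|\nu_k|\,\pi\big\|_1\le WB\,e^{-\tau/t_{\rm rel}}\le\eta/N.$$

It follows that the law of the output, restricted to success, is within $\ell^1$ distance $\eta$ of a multiple of $\phi_J$. It also follows that failure has probability at most $(1-1/B)^N+\eta\le2\eta$. These two facts give the lemma. ∎

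### 5.2 Cutting a domain

A *domain* is a subset of $\mathbb T_L$ of the form $I_1\times\dots\times I_d$, where each $I_i$ is either a proper arc or the whole cycle. It is a *box* if every factor is an arc. Put $\ell=\lceil30d\log n\rceil$, and let $a=a(d)$ be a large constant, fixed below.

Let $\Lambda$ be a domain whose largest factor $I_i$ has $R>\ell^a$ vertices. Define a function $\theta$ on $\Lambda$ by

* $\theta(v)=v_i-R/2$, if $I_i$ is an arc, identified with $\{1,\dots,R\}$;
* $\theta(v)=\operatorname{dist}(v_i,0)-L/4$, if $I_i$ is the whole cycle.

For an edge $e$, let $\theta(e)$ be the mean of the values at its endpoints. Put

$$\rho=R/\ell,\qquad\varepsilon=\ell^a/R^2,\qquad p(y)=\begin{cases}1,&y\le\rho,\\1-\varepsilon,&\rho<y\le2\rho,\\0,&y>2\rho.\end{cases}$$

For couplings $J$ on $\Lambda$, define

$$J_e^\pm=J_e\,p(\pm\theta(e)).$$

Then $J^+\vee J^-=J$. The couplings $J^\pm$ are supported on the domains $\Lambda^\pm=\{v\in\Lambda:\pm\theta(v)\le2\rho+1\}$. The $i$th factor of each is an arc with at most

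$$\tfrac12R+4\rho+3\le\tfrac12R\,(1+14/\ell)\le\tfrac34R\tag{5.1}$$

vertices.

Thus each half ends in a slightly subcritical layer. The layer is thick enough to hide the cut behind it, but $\varepsilon$ is so small that the two layers barely interact. The following lemma makes this precise.

**Lemma 5.3.** *If $a$ is large enough, then $\log W(J^+,J^-)\le C\log^Cn$ for every such domain and all couplings $0\le J\le\beta_c$ on it.*

Before proving this lemma, we complete the proof of the main result.

*Proof of Theorem 1.3.* We define a recursive procedure $\mathrm{Sample}(\Lambda,J)$, whose target is $\phi_J$.

1. If every factor of $\Lambda$ has at most $\ell^a$ vertices, apply Lemma 5.2 to the empty graph, and stop. This is permitted with $W=2^{d|\Lambda|}$, and $\log W\le C\log^Cn$.
2. Otherwise, call $\mathrm{Sample}(\Lambda^+,J^+)$ and $\mathrm{Sample}(\Lambda^-,J^-)$ independently.
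3. Glue the two outputs by Lemma 5.1.
4. Apply Lemma 5.2 to the result, with the bound on $W$ from Lemma 5.3.

Run $\mathrm{Sample}(\mathbb T_L,J)$, and convert the output to spins as in Section 2.1.

By (5.1), each cut reduces the volume by a factor $3/4$ or better, so the recursion has depth at most $4\log n$. Again by (5.1), the domains at depth $k$ have total volume at most $(1+14/\ell)^kn\le Cn$. The total volume of all calls, and hence their number, is therefore at most $Cn\log n$.

If both recursive calls were exact, the output of a call would have error at most $3\eta$. So the error of each call is at most $3\eta$ plus the errors of its two recursive calls. Choosing $\eta=\delta/(3Cn\log n)$ makes the final error at most $\delta$.

A call on $\Lambda$, excluding its recursive calls, takes time $O(|\Lambda|\log^Cn\,\log^2(1/\delta))$. Summing over all calls gives the stated bound. ∎

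### 5.3 The cost of gluing

We now prove Lemma 5.3. The first step applies in two settings. In the first, $H$ is a box $\Lambda$, regarded as a subset of $\mathbb Z^d$. In the second, $R=L$ and $H$ is a torus $\mathbb T_M$ with $M=2^jL\le2n$, to which $J$ and $\theta$ are lifted periodically. In both settings $|\theta(u)-\theta(v)|\le|u-v|$.

**Lemma 5.4.** *If $a$ is large enough, then in both settings*

$$\log W_H(J^+,J^-)\le C+C\varepsilon^2\sum_{u,v\in H:\ |u-v|\ge\rho}g_J(u,v)^2 .$$

*Proof.* We interpolate from $p_0=p$ to $p_2\equiv1$, keeping $p_s(y)=1$ for $y\le\rho$.

* For $s\in[0,1]$, let $p_s=1-\varepsilon$ on $(\rho,2\rho]$, and $p_s=s(1-\varepsilon)$ on $(2\rho,\infty)$.
* For $s\in[1,2]$, let $p_s=1-(2-s)\varepsilon$ on $(\rho,\infty)$.

Put $J_e(s,s')=J_e\,p_s(\theta(e))\,p_{s'}(-\theta(e))$. The four corners of $[0,2]^2$ give $J^+\wedge J^-$, $J^+$, $J^-$ and $J$. No coupling depends on both parameters. Therefore

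$$\log W_H=\int_0^2\!\!\int_0^2\sum_{e:\,\theta(e)>\rho}\ \sum_{e':\,\theta(e')<-\rho}\partial_sJ_e\;\partial_{s'}J_{e'}\;\operatorname{cov}_{J(s,s')}(\sigma_e,\sigma_{e'})\,ds\,ds'.\tag{5.2}$$

On $[1,2]^2$, both derivatives are at most $\varepsilon\beta_c$, and the endpoints of $e$ are at distance at least $\rho$ from those of $e'$. By the inequalities of Lebowitz and Griffiths, this region contributes at most the second term in the lemma.

Suppose next that $s<1$. Only edges with $\theta(e)>2\rho$ contribute to (5.2), and every edge with $\theta>\rho$ has coupling at most $(1-\varepsilon)\beta_c$. Let $K$ be the set given by (Z4) for $t=\varepsilon\beta_c$, and put $r=\operatorname{diam}K+1$. Since $1/\varepsilon\le n$, we have $r\le CR\,\ell^{\,C-a/2}+1$, where $C$ does not depend on $a$. As $R>\ell^a$, we may fix $a$ so large that

$$\ell r+1\le\rho.$$

Let $v$ satisfy $\theta(v)<0$, and let $z$ satisfy $\theta(z)>\rho+r$. Every edge meeting $z+K$ has $\theta>\rho$. The Simon–Lieb inequality, Griffiths' inequality and (Z4) therefore give

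$$g_{J(s,s')}(z,v)\le\tfrac12\max_{|z'-z|\le r}g_{J(s,s')}(z',v).$$

An endpoint $z$ of $e$ has $\theta(z)>2\rho-1$, so this inequality can be iterated $\ell$ times from $z$. This gives $g_{J(s,s')}(z,v)\le2^{-\ell}$, and by Lebowitz' inequality the covariance in (5.2) is at most $2\cdot4^{-\ell}$.

There are at most $d^2(2n)^{2d}$ pairs of edges. By the choice of $\ell$, the region $s<1$ thus contributes at most $C$. The region $s'<1$ is symmetric. ∎

*Proof of Lemma 5.3.* If $\Lambda$ is a box, then Lemma 5.4, (Z1) and Griffiths' inequality give

$$\log W\le C+C\varepsilon^2R^{2d}\rho^{4-2d}=C+C\ell^{\,2a+2d-4},$$

as required.

If $\Lambda$ is not a box, then $R=L$, and we regard $J$ as couplings on all of $\mathbb T_L$. Applying the same estimate directly would lose a power of $L$ when $d>4$, because of the term $n^{-1/2}$ in Lemma 4.2. We remove this term by passing to a cover.

Multiplying all couplings by $1-1/n$ changes each of the four logarithms in $\log W$ by at most $d\beta_c$. We may therefore assume that $J\le\beta:=(1-1/n)\beta_c$. Let $M$ be the least number of the form $2^jL$ which is at least $n$. For couplings $I\le\beta$ on $\mathbb T_L$, put

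$$F(I)=\log Z_L(I)-(L/M)^d\log Z_M(I).$$

We claim that

$$0\le F(I)\le C\log^Cn.\tag{5.3}$$

The lower bound is part of Lemma 4.1. For the upper bound, note that $F(0)=0$. By periodicity,

$$\frac d{ds}F(sI)=\sum_{uv}I_{uv}\big(g^L_{sI}(u,v)-g^M_{sI}(\tilde u,\tilde v)\big),$$

where the sum is over the edges of $\mathbb T_L$ and $\tilde u\tilde v$ is any lift of $uv$. By Lemma 4.1, each difference is at most the sum of $g^M_{sI}(\tilde u,\cdot)$ over the other lifts of $v$. By Griffiths' inequality and both parts of (Z5), that sum is at most

$$\sum_{k\ne0}g_{s\beta}(\tilde v-\tilde u+Lk)\le C\chi(s\beta)/n.$$

Hence $F(I)\le C\int_0^1\chi(s\beta)\,ds$, and (Z2) gives (5.3).

Applying (5.3) to $J$, $J^+\wedge J^-$, $J^+$ and $J^-$, we obtain

$$\log W\le(L/M)^d\log W_{\mathbb T_M}+C\log^Cn.$$

On $\mathbb T_M$, (Z1) and (Z5) give $g_J(u,v)\le C|u-v|^{2-d}+C\chi(\beta)/M^d$. Lemma 5.4 then yields

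$$(L/M)^d\log W_{\mathbb T_M}\le C+C\varepsilon^2n\Big(\rho^{4-d}\log M+\frac{\chi(\beta)^2}{M^d}\Big).$$

Here $\varepsilon^2n\rho^{4-d}=\ell^{\,2a+d-4}$. Also $\chi(\beta)\le\kappa n$ by (Z2), and $M^d\ge n^4$, so the last term is bounded. This completes the proof. ∎

## 6 A fully-polynomial randomized approximation scheme

The susceptibility of the finite system is $\chi_J=\mathbb E_J(\mathcal M^2)/n$.

**Corollary 6.1.** *Let $d\ge4$, let $0\le J\le\beta_c$ on $\mathbb T_L$, and let $\epsilon,\eta\in(0,1/2)$. With probability at least $1-\eta$, the susceptibility $\chi_J$ can be approximated to relative error $\epsilon$ in time*

$$O\big(n\log^Cn\;\epsilon^{-2}\log^2(1/\epsilon)\,\log(1/\eta)\big).$$

*Proof.* Lebowitz' inequality gives $\operatorname{var}(\mathcal M^2)\le2(\mathbb E_J\mathcal M^2)^2$. By Chebyshev's inequality, the mean of $\mathcal M^2/n$ over $k=\lceil16\epsilon^{-2}\rceil$ independent exact samples has relative error at most $\epsilon$ with probability at least $7/8$.

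Using instead the samples of Theorem 1.3, with $\delta=1/(8k)$, lowers this probability by at most $1/8$. The median of $O(\log(1/\eta))$ independent such means has the required accuracy. ∎
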